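\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[subsection]{Claim}
\newtheorem{remark}[subsection]{Remark}

\def\BC{{\mathbb{C}}}
\def\BA{{\mathbb{A}}}
\def\CA{{\mathcal{A}}}
\def\CC{{\mathcal{C}}}
\def\CD{{\mathcal{D}}}
\def\CE{{\mathcal{E}}}
\def\CH{{\mathcal{H}}}
\def\CK{{\mathcal{K}}}
\def\CM{{\mathcal{M}}}
\def\CN{{\mathcal{N}}}
\def\CO{{\mathcal{O}}}
\def\CP{{\mathcal{P}}}
\def\fa{{\mathfrak{a}}}
\def\fb{{\mathfrak{b}}}
\def\fc{{\mathfrak{c}}}
\def\fd{{\mathfrak{d}}}
\def\fg{{\mathfrak{g}}}
\def\fm{{\mathfrak{m}}}
\def\fn{{\mathfrak{n}}}
\def\fz{{\mathfrak{z}}}
\def\fA{{\mathfrak{A}}}
\def\fL{{\mathfrak{L}}}
\def\e{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
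\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title{Hamiltonian Lie algebras and a question of Sierra and Walton}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an affine Poisson variety which is symplectic away from finitely many points. We prove the ascending chain condition on two-sided ideals for the enveloping algebra of the Lie algebra $\CO(X)$, and for that of any of its quantizations. The same holds for divergence-free and contact vector fields. The proof combines induced $D$--modules with an induction on the size of minors.
\end{abstract}

\maketitle

\section{Introduction}

\noindent The functions on an affine Poisson variety $X$ form an infinite-dimensional Lie algebra:
\begin{equation}
\label{eqn:poisson}
\fL = \Big( \CO(X), \{\cdot,\cdot\} \Big)
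\end{equation}
So does any \textbf{quantization} of $X$, with respect to the commutator. By this we mean a filtered algebra $A = \bigcup_{i \geq 0} A_i$ with $\gr A = \CO(X)$, such that $[A_i,A_j] \subset A_{i+j-\kappa}$ for a fixed $\kappa \geq 1$ and the commutator induces the Poisson bracket. The enveloping algebras $U(\fL)$ of these Lie algebras are not noetherian, because $\fL$ contains infinite-dimensional abelian subalgebras. We will study whether they are \textbf{weakly noetherian}, i.e.\ whether they satisfy the ascending chain condition on two-sided ideals. \\

\noindent Sierra and Walton asked this question for the positive Witt algebra (\cite{SW2}, Question 0.11), after showing in \cite{SW1} that its enveloping algebra is not noetherian. A positive answer was conjectured in \cite{PS1}. For the Witt algebra and its relatives, the chain condition was established for ideals with quadratic generators or with radical associated graded in \cite{PS1}, for completely prime ideals in \cite{IS}, and for the images of orbit homomorphisms in \cite{Ph}. See \cite{Pe}, \cite{PT} for further recent results on these ideals. On the other hand, the condition fails for loop algebras (\cite{PS2}). All of these Lie algebras live on curves, and we know of no result in the literature which decides the question for \eqref{eqn:poisson} when $X$ is the symplectic plane. Our main result is the following: \\

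\begin{theorem}
\label{thm:main}
Let $X$ be an irreducible affine Poisson variety over $\BC$ of dimension $\geq 2$, which is smooth and symplectic outside a finite set. Let $\fL$ be $\CO(X)$, or a quantization of $X$, or a central extension of either by a finite-dimensional space. Then $U(\fL)$ is weakly noetherian.
\end{theorem}

\noindent Examples of such $\fL$ include the Weyl algebras, the differential operators on any smooth connected affine variety, the Lie algebra $W_{1+\infty}$, Feigin's $\mathfrak{gl}(\lambda)$ (a central quotient of $U(\mathfrak{sl}_2)$, see \cite{Fe}), and the quantizations of Kleinian singularities. In each case, every two-sided ideal of $U(\fL)$ is finitely generated as such, and has finitely many minimal primes over it. The same method applies to two other geometric structures: \\

\begin{theorem}
\label{thm:cartan}
Let $X$ be a smooth connected affine variety over $\BC$ of dimension $\geq 2$, endowed with a volume form or a contact structure. If $\fL$ is the Lie algebra of vector fields which preserve this structure, then $U(\fL)$ is weakly noetherian.
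\end{theorem}

\noindent In particular, the Cartan type Lie algebras $S_n$ ($n \geq 2$) and $H_{2n}$, $K_{2n+1}$ ($n \geq 1$) have weakly noetherian enveloping algebras. Both Theorems follow from Theorem \ref{thm:sym}, which concerns invariant ideals in symmetric algebras. Its proof has three steps: \\

\begin{itemize}
\item in Section \ref{sec:dmod}, we break up equivariant coherent sheaves into elementary modules and finite-dimensional ones \\

\item in Section \ref{sec:tensor}, we show that tensor products of such sheaves are noetherian, over any finitely generated base ring \\

\item in Section \ref{sec:sym}, we show that a non-zero invariant ideal contains all sufficiently large minors, and we argue by induction on the size of these minors \\
\end{itemize}

\noindent Several of our tools have precedents. The passage to induced $D$--modules is that of the Lie$^*$ algebras of \cite{BD} and the pseudoalgebras of \cite{BDK}, and it allows us to avoid the classification of irreducible modules (\cite{Ru}). Holonomicity was used to obtain finiteness results for Poisson varieties in \cite{ES}. The noetherian property for tensor products of tensor field modules appears in \cite{FKK}, for subalgebras of finite codimension in the Lie algebra of all polynomial vector fields. Claim \ref{claim:large} is a leading term argument akin to those of \cite{IS}, and the occurrence of alternating elements in ideals is akin to the standard identities of \cite{Pe}. Claim \ref{claim:trace} is a commutative form of the trace identities of Razmyslov and Zubrilin (\cite{Ra}, \cite{Zu}), and induction on rank is a familiar device in equivariant noetherianity (\cite{Dr}).

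\section{Vector fields and $D$--modules}
\label{sec:dmod}

\subsection{}
\label{sub:diff}

Unadorned tensor products are over $\BC$. Let $X$ be an irreducible affine variety of dimension $d \geq 2$, and let $Z \subset X$ be a finite set such that $X^\circ = X \backslash Z$ is smooth. We write $\CO = \CO(X)$, $\Theta = \text{Der}(\CO)$, and $\fm \subset \CO$ for the ideal of $Z$. For any index $a$, a superscript $(a)$ means ``placed in the $a$--th tensor factor''. We let $I_{ab} \subset \CO^{\otimes s}$ be the ideal generated by all $f^{(a)} - f^{(b)}$. \\

\noindent Differential operators between modules are understood in the sense of Grothendieck. If $P : M \rightarrow M'$ has order $\leq \nu$, then for any ideal $\fb$ we have:
\begin{equation}
\label{eqn:continuity}
P(\fb^{n+\nu} M) \subset \fb^n M'
\end{equation}
A map $M_1 \otimes ... \otimes M_s \rightarrow M'$ is called \textbf{polydifferential} if it is a differential operator of bounded order in each argument. It is then a differential operator of $\CO^{\otimes s}$--modules, where $\CO^{\otimes s}$ acts on $M'$ through multiplication. Hence \eqref{eqn:continuity} implies that:
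\begin{equation}
\label{eqn:local}
\text{a polydifferential map vanishes on } I_{ab}^n (M_1 \otimes ... \otimes M_s) \text{ for } n \gg 0
\end{equation}

\begin{definition}
\label{def:admissible}
A Lie subalgebra $\fg \subset \Theta$ is called \textbf{admissible} if:
\begin{enumerate}
\item[(a)] it is the image of a differential operator $\alpha : L \rightarrow \Theta$, where $L$ is a free $\CO$--module of finite rank
\item[(b)] it spans the tangent space at every point of $X^\circ$
\item[(c)] the only non-empty closed conic coisotropic subvarieties of $T^*X^\circ$ preserved by $\fg$ are the zero section and $T^*X^\circ$
\end{enumerate}
\end{definition}

\noindent We fix such $\fg$ and $\alpha$. A $\fg$--module will be called \textbf{negligible} if it is finite-dimensional, and has a filtration by submodules whose quotients are killed by $\alpha(\fm^n L)$ for some $n$. This property is preserved by subquotients and extensions. \\

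\noindent A \textbf{$\fg$--sheaf} is a finitely generated $\CO$--module $F$ with an action of $\fg$, such that:
$$
v(fu) = v(f) u + f v(u) \qquad \forall \, v \in \fg, \ f \in \CO, \ u \in F
$$
and such that $\ell \mapsto \alpha(\ell) u$ is a differential operator $L \rightarrow F$ for every $u$. By the Leibniz rule, the action map $L \otimes F \rightarrow F$ is then polydifferential. Examples are $\CO$, $\Theta$, the K\"ahler differentials $\Omega^1$, and tensor products over $\CO$ of $\fg$--sheaves. The Fitting ideals of $F$ are preserved by $\fg$, so (b) implies that $F$ is locally free on $X^\circ$. We call $F$ \textbf{saturated} if $F = \Gamma(X^\circ,F)$.

\subsection{}
\label{sub:category}

Choose a surjection $R = \BC[x_1,...,x_e] \twoheadrightarrow \CO$, and let $D$ be the Weyl algebra of $R$. To any $\fg$--sheaf $F$ we associate the finitely generated right $D$--module:
$$
F_D = F \otimes_R D = \Diff(R,F)
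$$
Here $D$ acts by precomposition, and $\fg$ acts $D$--linearly by postcomposition. Let $\CC$ be the category of right $D$--modules with a $D$--linear action of $\fg$ which are subquotients of some $F_D$. For any $\CM \in \CC$ and $P \in \CM$:
\begin{equation}
\label{eqn:star}
\ell \mapsto \alpha(\ell) P \quad \text{is a differential operator } L \rightarrow \CM
\end{equation}
with respect to the right action of $R$ on $\CM$. Indeed, for $\CM = F_D$ this is property \eqref{eqn:local} of the polydifferential map $\ell \otimes g \mapsto \alpha(\ell) P(g)$. Define the $\fg$--modules:
$$
h_i(\CM) = \Tor_i^D(\CM,R), \qquad h = h_0
$$
They vanish for $i > e$. Moreover, $h(F_D) = F$ via $P \mapsto P(1)$, and $h_i(F_D) = 0$ for $i>0$. We will use the following standard theorems (see \cite{HTT}): \\

\begin{itemize}
\item (Kashiwara) Taking the sections killed by the ideal of $X$ is an equivalence from coherent right $D$--modules on $\BA^e \backslash Z$ supported on $X^\circ$, to coherent right modules over the sheaf $\CD$ of differential operators on $X^\circ$. \\

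\item (Sato-Kawai-Kashiwara, Gabber) The characteristic variety of a coherent $\CD$--module is coisotropic. \\

\item (Bernstein) If $\CM$ is holonomic, then all $h_i(\CM)$ are finite-dimensional. \\
\end{itemize}

\noindent Let $\CM^\circ$ be the $\CD$--module which corresponds to $\CM \in \CC$. This functor is exact, and $(F_D)^\circ = F \otimes_\CO \CD$. By a submodule of $\CM^\circ$ we always mean a $\fg$--stable coherent $\CD$--submodule. Each of these has the form $\CN^\circ$ for a subobject $\CN \subset \CM$. The order filtration on $F \otimes_\CO \CD$ induces a good filtration on $\CM^\circ$, which is preserved by:
\begin{equation}
\label{eqn:tilde}
\widetilde{v}(P) = v P - P v, \qquad v \in \fg
\end{equation}
because $\widetilde{v}(u \otimes Q) = v(u) \otimes Q + u \otimes [v,Q]$. The \textbf{rank} of $\CM$ is the generic rank of $\gr \CM^\circ$ on $T^*X^\circ$. It is additive in exact sequences.

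\begin{proposition}
\label{prop:rank}
If $\CM \in \CC$ has rank $0$, then $\CM^\circ$ is a vector bundle killed by $\fg$, and $h_i(\CM)$ is negligible for all $i \geq 0$.
\end{proposition}

\begin{proof}
Since $\widetilde{v}(PQ) = \widetilde{v}(P)Q + P[v,Q]$, the characteristic variety of $\CM^\circ$ is preserved by $\fg$. By (c), it is contained in the zero section. Hence $\CM^\circ$ is a vector bundle with a flat connection, and a $\CD$--linear endomorphism which vanishes on one fiber is zero. By \eqref{eqn:continuity} and \eqref{eqn:star}, $\alpha(\ell)$ vanishes on the fiber at $y \in X^\circ$ as soon as $\ell$ vanishes to high order at $y$. Such elements $\ell$, for two different points $y$, span $L$. Thus $\fg$ kills $\CM^\circ$. \\

\noindent For $P \in \CM$, the image of \eqref{eqn:star} therefore lies in a finitely generated $R$--module supported on $Z$. Applying \eqref{eqn:continuity} to finitely many generators $P$, we see that $\alpha(\fm^n L)$ kills $\CM$ for $n \gg 0$. Finally, $\CM$ is holonomic, because it is so outside the finite set $Z$. Bernstein's theorem completes the proof.
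\end{proof}

\subsection{}
\label{sub:elementary}

For a subobject $\CE \subset F_D$, let $\CE^\flat = \CE \cap \Diff(\CO,F)$ be the set of its elements killed by the ideal of $X$. It is non-zero if $\CE$ is, because every element of $\CE$ is killed by a power of this ideal. It is preserved by postcomposition with $\fg$, and by precomposition with $\CO$ and $\Theta$ (since derivations of $\CO$ lift to $R$).

\begin{definition}
\label{def:elementary}
An \textbf{elementary object} is a subobject $\CE \subset F_D$ such that:
\begin{itemize}
\item $F$ is a saturated $\fg$--sheaf
\item $\CE^\circ$ is simple, i.e.\ it is non-zero and has no proper non-zero submodules
\item $\CE = G \cdot D$ for a finitely generated right $\CO$--module $G \subset \CE^\flat$ preserved by \eqref{eqn:tilde}
\end{itemize}
Two elementary objects $\CE,\CE'$ are \textbf{equivalent} if $\CE^\circ \cong \CE'^\circ$, compatibly with $\fg$.
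\end{definition}

\noindent The operators \eqref{eqn:tilde} make $G$ into a $\fg$--sheaf, by the argument which proved \eqref{eqn:star}. The \textbf{elementary module} $E$ attached to $\CE$ is the quotient of:
$$
\{P(1), \ P \in \CE\} \subset F
$$
by its $\fg$--invariants. These invariants form a finite-dimensional space. Indeed, if $u \neq 0$ is invariant, then $F/\CO u$ is locally free on $X^\circ$, so $u$ vanishes nowhere on $X^\circ$. Since $\CE = G \cdot D$, we have a surjective map of $\fg$--modules:
\begin{equation}
\label{eqn:ev}
\ev : G \twoheadrightarrow E, \qquad P \mapsto P(1)
\end{equation}
For any $\ell \in L$, we also have a linear map in the opposite direction:
\begin{equation}
\label{eqn:q}
Q_\ell : E \rightarrow \CE^\flat, \qquad Q_\ell(u) = \Big( f \mapsto \alpha(f\ell) u \Big)
\end{equation}
To see that $Q_\ell(u) \in \CE$, write $u = P(1)$. By \eqref{eqn:star}, there are $P_j \in \CE$ and $\partial_j \in D$ such that $\alpha(f\ell) P = \sum_j P_j \cdot \partial_j(f)$ for all $f \in R$. Evaluating at $1$ gives $Q_\ell(u) = \sum_j P_j \partial_j$. Because we have divided by the invariants, the maps $Q_\ell$ have no common kernel. The following result will be proved in the Appendix.

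\begin{proposition}
\label{prop:embed}
Suppose that $\CE \in \CC$ has positive rank, has no non-zero elements supported on $Z$, and that $\CE^\circ$ is simple. Then $\CE^\circ$ embeds into $(F_D)^\circ$ for some saturated $\fg$--sheaf $F$. For any saturated $F$, such an embedding comes from an embedding $\CE \subset F_D$.
\end{proposition}

\begin{proposition}
\label{prop:filtration}
Let $\CM \in \CC$.
\begin{enumerate}
\item $\CM$ has a finite filtration whose quotients have rank $0$ or are elementary.
\item $h_i(\CM)$ is negligible for all $i \geq 1$.
\item $h(\CM)$ has a finite filtration whose quotients are negligible, except for one quotient of $E$ for each elementary object $\CE$ in part (1).
\item If $\CE,\CE'$ are equivalent elementary objects, then $E'$ has a finite filtration whose quotients are negligible or subquotients of $E$.
\end{enumerate}
\end{proposition}

\begin{proof}
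(1) As $D$ is noetherian, it suffices to find a non-zero subobject of $\CM \neq 0$ which has rank $0$ or is elementary. Assume that all non-zero subobjects have positive rank, and choose one, $\CN$, of minimal rank. By Proposition \ref{prop:rank}, every non-zero submodule of $\CN^\circ$ contains $(\fg\CN)^\circ$. The latter is non-zero, because by \eqref{eqn:tilde} an element $v \in \fg$ acts on $\gr \CN^\circ$ as multiplication by its symbol. So $(\fg \CN)^\circ$ is simple, and Proposition \ref{prop:embed} embeds $\fg\CN$ into some $F_D$. Let $G \neq 0$ consist of the elements of $(\fg\CN)^\flat$ of order $\leq j$, for large $j$. Then $G \cdot D$ is $\fg$--stable by \eqref{eqn:tilde}, hence elementary. \\

\noindent (2) We use descending induction on $i$, for all $\CM$ at once. By part (1) and Proposition \ref{prop:rank}, we may assume that $\CM = \CE \subset F_D$ is elementary. Then $h_i(\CE) = h_{i+1}(F_D/\CE)$. \\

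\noindent (3) The kernel of $h(\CE) \rightarrow F$ is $h_1(F_D/\CE)$, so $h(\CE)$ surjects onto $E$ with negligible kernel. Now use Proposition \ref{prop:rank} and the right exactness of $h$. \\

\noindent (4) By Proposition \ref{prop:embed}, we may embed $\CE'$ into the same $F_D$ as $\CE$, in such a way that $\CE^\circ = \CE'^\circ$. By Proposition \ref{prop:rank}, the maps from $h(\CE \cap \CE')$ to $h(\CE)$ and to $h(\CE')$ have negligible kernels and cokernels.
\end{proof}

\subsection{}
\label{sub:simple}

For any $0 \neq f \in \fm$, the open set $X_f \subset X^\circ$ is smooth and affine. If $\CE$ is elementary, then $\CE^\flat$ embeds into its localization $\CE^\flat_f = \Gamma(X_f,\CE^\circ)$, which is a module over:
$$
\CA_f = U(\fg) \otimes \CD(X_f)^{\text{op}}
$$
By Proposition \ref{prop:rank}, no non-zero $\CM^\circ$ is supported on a proper closed subset of $X^\circ$. Therefore, submodules of $\CM^\circ$ are in bijection with $\CA_f$--submodules of $\Gamma(X_f,\CM^\circ)$. It follows that $\CE^\flat_f$ is a simple $\CA_f$--module. By considering graphs inside $\CE \oplus \CE'$, it also follows that inequivalent objects give non-isomorphic modules. \\

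\noindent These modules have countable dimension over $\BC$, so their endomorphisms are scalars (Dixmier's lemma). By the Jacobson density theorem, their ordered $s$--fold tensor products are pairwise non-isomorphic simple $\CA_f^{\otimes s}$--modules with only scalar endomorphisms. They remain so after any extension of the ground field.

\section{Tensor modules}
\label{sec:tensor}

\subsection{}

A \textbf{tensor module} with $s \geq 0$ factors is a $\fg$--module of the form:
$$
T = F_1 \otimes ... \otimes F_s
$$
where the $F_a$ are $\fg$--sheaves. Let $B$ be a finitely generated commutative $\BC$--algebra. An ideal $\fa \subset B \otimes \CO$ will be called \textbf{cofinite} if $\fa \subset B \otimes \fm$ and $(B \otimes \CO)/\fa$ is a finite $B$--module. Products of cofinite ideals are cofinite. We extend $\alpha$ by $B$--linearity and set:
$$
\fg(\fa) = \alpha \Big( \fa \cdot (B \otimes L) \Big) \subset B \otimes \fg
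$$
This is a set of $B$--linear operators on $B \otimes T$. We do not need it to be a Lie algebra.

\begin{theorem}
\label{thm:tensor}
For any $B$, any cofinite ideal $\fa$ and any tensor module $T$, the $B$--submodules of $B \otimes T$ which are preserved by $\fg(\fa)$ satisfy the ascending chain condition.
\end{theorem}

\noindent Note that the statement becomes stronger when $\fa$ is made smaller.

\subsection{}

Let $\{\CE_i\}$ be a finite collection of pairwise inequivalent elementary objects, with associated $G_i$ and $E_i$. For any word $w = (i_1,...,i_s)$ with $s \geq 1$, write:
$$
E_w = E_{i_1} \otimes ... \otimes E_{i_s}
$$
and define $G_w$, $\CE_w^\flat$ and $\ev : G_w \twoheadrightarrow E_w$ likewise. Let $\Gamma$ be the stabilizer of $w$ in the symmetric group $S(s)$, and let $\e \in \BC[\Gamma]$ be a primitive idempotent. Given a cofinite ideal $\fa$, we set:
\begin{equation}
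\label{eqn:j}
J = \prod_{a=1}^s \fa^{(a)} \prod_{1 \leq a < b \leq s} I_{ab} \ \subset \ B \otimes \CO^{\otimes s}
\end{equation}

\begin{proposition}
\label{prop:density}
Let $B$ be a domain, and let $N \subset B \otimes \e E_w$ be a non-zero $B$--submodule preserved by $\fg(\fa)$. Then there exist $0 \neq \beta \in B$ and $p \geq 1$ such that:
\begin{equation}
\label{eqn:density}
N \ \supset \ \beta \cdot \e \ev \Big( J^p (B \otimes G_w) \Big)
\end{equation}
\end{proposition}

\begin{proof}
Let $k$ be the fraction field of $B$, and consider:
$$
\CP = \BC[S(s)] \otimes \bigoplus_{w'} \CE_{w'}^\flat
$$
where $w'$ goes over all words of length $s$. An element of $\CP$ defines a map from $\CO^{\otimes s}$ to $\bigoplus_{w'} E_{w'}$, by the rule $(\sigma \otimes P)(g) = \sigma(P(g))$. The following operations act on $\CP$:
\begin{itemize}
\item precomposition with $f^{(a)}$ and $\theta^{(a)}$, for $f \in \CO$ and $\theta \in \Theta$
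\item precomposition with $\tau \in S(s)$, which sends $\sigma \otimes P$ to $\sigma\tau \otimes \tau^{-1}P\tau$
\item the operators $v^{(a)} : \sigma \otimes P \mapsto \sigma \otimes v^{(a)} P$, for $v \in \fg$
\end{itemize}
Define:
\begin{align*}
&\CK = \Big\{ P \in B \otimes \CP \text{ such that } P(B \otimes \CO^{\otimes s}) \subset N \Big\} \\
&\CK' = \Big\{ P \in k \otimes \CP \text{ such that } \beta P \cdot J^n \subset \CK \text{ for some } 0 \neq \beta \in B \text{ and some } n \Big\}
\end{align*}
The first two kinds of operations preserve $\CK$, and hence also the $k$--vector space $\CK'$. \\

\noindent \emph{Step 1: $\CK'$ is preserved by the operators $v^{(a)}$.} Since $J$ is finitely generated, it suffices to show that $v^{(a)} P \in \CK'$ for $P \in \CK$. We index the factors of $L \otimes \CO^{\otimes s}$ by $0,1,...,s$, and consider the $B$--linear maps on $B \otimes L \otimes \CO^{\otimes s}$ given by:
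$$
\Phi_b(\ell \otimes g) = \big( \alpha(\ell)^{(b)} P \big)(g), \qquad \Phi(\ell \otimes g) = \sum_{b=1}^s \Phi_b(\ell \otimes g) = \alpha(\ell) \cdot P(g)
$$
The map $\Phi$ sends multiples of $\fa^{(0)}$ into $N$. By \eqref{eqn:local}, there exists $n$ such that each $\Phi_b$ kills multiples of $I_{0b}^n$. Put $\fb = \fa^{(0)} \prod_{b \neq a} I_{0b}^n$. Identifying the factors $0$ and $a$ shows that $J^n \subset \fb + I_{0a}$, and so $J^{n^2} \subset \fb + I_{0a}^n$. Given $j \in J^{n^2}$, choose $j' \in \fb$ which is congruent to $j$ modulo $I_{0a}^n$. Then for all $\ell$ and $g$:
$$
\big( \alpha(\ell)^{(a)} P \big)(jg) = \Phi_a \big( j' \cdot (\ell \otimes g) \big) = \Phi \big( j' \cdot (\ell \otimes g) \big) \in N
$$
as required. \\

\noindent \emph{Step 2: an element of $\CK'$.} Take $0 \neq t \in N$. Since the maps \eqref{eqn:q} have no common kernel, there are $\ell_1,...,\ell_s \in L$ such that $Q = Q_{\ell_1} \otimes ... \otimes Q_{\ell_s}$ does not kill $t$. We claim that:
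\begin{equation}
\label{eqn:pt}
P_t = \sum_{\sigma \in S(s)} \sigma \otimes Q(\sigma^{-1} t) \ \in \ \CK'
\end{equation}
Consider the $B$--linear map $\Psi(\ell'_1 \otimes ... \otimes \ell'_s) = \alpha(\ell'_1) ... \alpha(\ell'_s) t$ on $B \otimes L^{\otimes s}$. It sends multiples of $J$ into $N$. It is a sum of terms indexed by functions $\{1,...,s\} \rightarrow \{1,...,s\}$, which record the factor of $t$ on which each $\alpha(\ell'_b)$ acts. By \eqref{eqn:local}, the terms indexed by non-injective functions kill multiples of $J^n$ for $n \gg 0$. The remaining terms give:
$$
P_t(g) = \Psi \big( g \cdot (\ell_1 \otimes ... \otimes \ell_s) \big) \in N \qquad \forall g \in J^n
$$
which proves \eqref{eqn:pt}. \\

\noindent \emph{Step 3: conclusion.} Take $0 \neq f \in \fm$ and localize at $f^{\otimes s}$. By Step 1, $\CK'$ becomes a submodule over $k \otimes \CA_f^{\otimes s}$. By Subsection \ref{sub:simple}, it therefore has the form:
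$$
\CK'_f = \bigoplus_{w'} V_{w'} \otimes (\CE^\flat_{w'})_f
$$
for certain subspaces $V_{w'} \subset k[S(s)]$. Stability under precomposition with $\Gamma$ means that $V_w \cdot \Gamma \subset V_w$. The $w$--component of \eqref{eqn:pt} is $\sum_{\sigma \in \Gamma} \sigma \otimes Q(\sigma^{-1}t)$. It is non-zero, and it is fixed by left multiplication with $\e$ because $t = \e t$. So $V_w$ has non-zero intersection with the minimal right ideal $\e k[\Gamma]$, and thus $\e \in V_w$. \\

\noindent Hence for any $P \in G_w$, the annihilator in $\CO^{\otimes s}$ of $\e \otimes P$ modulo $\CK'$ contains a power of $f^{\otimes s}$, for every $f \in \fm$. Any $s$ points of $X^\circ$ lie in a common $X_f$, so this annihilator contains a power of $\prod_a \fm^{(a)}$. As $\fa \subset B \otimes \fm$, we conclude that $\e \otimes P \in \CK'$. Applying this to finitely many generators $P$ of $G_w$ gives \eqref{eqn:density}, since $\ev(P \cdot j) = P(j)$.
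\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tensor}]
We use induction on $s$, the case $s=0$ being the Hilbert basis theorem. Apply parts (3) and (4) of Proposition \ref{prop:filtration} to each factor $F_a = h((F_a)_D)$. We see that $T$ has a finite filtration by subquotients of $s$--fold tensor products, whose factors are negligible or belong to a collection $\{E_i\}$ as above. After shrinking $\fa$, a negligible factor is filtered by copies of the trivial module $\BC$. Such products are thus covered by \eqref{eqn:ev} and the induction hypothesis. It remains to treat:
$$
M = B \otimes \e E_w
$$
By noetherian induction, we may assume that the statement holds for all proper quotients of $B$ and all cofinite ideals. If $\beta\beta' = 0$ for non-zero $\beta,\beta' \in B$, then $\beta M$ and $M/\beta M$ are covered by this assumption. So we may suppose that $B$ is a domain. \\

\noindent Consider an ascending chain in $M$ whose first term $N$ is non-zero, and let $N_0$ be the right-hand side of \eqref{eqn:density}. For $q \gg 0$, the vector fields $\fg(\fa^q)$ preserve each of the ideals in the product \eqref{eqn:j}, and hence they preserve $N_0$. It suffices to prove the chain condition for $M/N_0$ with respect to $\fg(\fa^q)$. It holds for $M/\beta M$ by assumption, while $\beta M/N_0$ is a quotient of $W/J^pW$, where $W = B \otimes G_w$. By the Artin-Rees lemma:
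$$
\bigcap_{a} (\fa^{(a)})^{n} W \ \cap \ \bigcap_{a<b} I_{ab}^{n} W \ \subset \ J^p W \qquad \text{for } n \gg 0
$$
So $W/J^pW$ is a subquotient of the direct sum of the following modules: \\

\begin{itemize}
\item $W/I_{ab}^n W$. The module $(G_{i_a} \otimes G_{i_b})/I_{ab}^n$ is filtered by quotients of the $\fg$--sheaves $\Sym_\CO^j \Omega^1 \otimes_\CO G_{i_a} \otimes_\CO G_{i_b}$. \\

\item $W/(\fa^{(a)})^n W$. The module $(B \otimes G_{i_a})/\fa^n$ is finite over $B$, and by \eqref{eqn:continuity} it is killed by $\fg(\fa^q)$ for $q \gg 0$. \\
\end{itemize}

\noindent In both cases we obtain a finite filtration by quotients of modules $B \otimes T'$, where $T'$ has $s-1$ factors. The induction hypothesis completes the proof.
\end{proof}

\section{Symmetric algebras}
\label{sec:sym}

\subsection{}

Let $\fn$ be a positive power of $\fm$. In this Section, a subspace of a $\fg$--module will be called \textbf{stable} if it is preserved by $\alpha(\fn L)$. Fix a $\fg$--sheaf $G$ and a finitely generated commutative algebra $B$ with trivial action of $\fg$, and consider:
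$$
S = B \otimes \Sym(G)
$$
where the symmetric algebra is taken over $\BC$. Let $\mu : G^{\otimes n} \rightarrow S$ denote multiplication, and let $\Alt$ denote antisymmetrization in $\CO^{\otimes r}$. We have a map of $\fg$--modules:
\begin{equation}
\label{eqn:phi}
\phi : \Lambda_r = \CO^{\otimes r} \otimes G^{\otimes r} \longrightarrow S, \qquad \phi(g \otimes u) = \mu(\Alt(g) \cdot u)
\end{equation}
Its image is spanned by the $r \times r$ \textbf{minors} $\det(f_i u_j)$, where $f_i \in \CO$ and $u_j \in G$. Let $\fd_r \subset S$ be the ideal they generate, so that $S = \fd_0 \supset \fd_1 \supset ...$. Let $\fA_r \subset \CO^{\otimes n}$ be the ideal generated by the alternating functions of any $r$ among the $n$ points. Then:
\begin{equation}
\label{eqn:minors}
\mu(\fA_r \cdot G^{\otimes n}) \subset \fd_r
\end{equation}
We will need two facts about alternating functions, which are proved in the Appendix.

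\begin{claim}
\label{claim:large}
Fix $n,p \geq 1$, and let $J = \prod_a \fn^{(a)} \prod_{a<b} I_{ab} \subset \CO^{\otimes n}$. For $r \gg 0$, every alternating element of $\CO^{\otimes r}$ lies in the ideal generated by the copies of $J^p$ placed in any $n$ of the $r$ factors.
\end{claim}

\begin{claim}
\label{claim:trace}
Let $a,a' \in \CO^{\otimes r}$ be alternating, $\pi \in \CO^{\otimes r}$ symmetric, and $f \in \CO$. Then:
\begin{align}
&a(y_1,...,y_r) \prod_{i=1}^r \big( f(y_0) - f(y_i) \big) \in \fA_{r+1} \label{eqn:ch} \\
&\big( \pi(y_1,...,y_r) - \pi(z_1,...,z_r) \big) \, a(y_1,...,y_r) \, a'(z_1,...,z_r) \in \fA_{r+1} \label{eqn:swap}
\end{align}
as functions of $r+1$ and $2r$ points of $X$, respectively.
\end{claim}

\begin{proposition}
\label{prop:finite rank}
For any $r \geq 1$ and any tensor module $T$, the stable $S$--submodules of $(S/\fd_r) \otimes T$ satisfy the ascending chain condition.
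\end{proposition}

\begin{proof}
For $r=1$ we have $S/\fd_1 = B$, and the statement is Theorem \ref{thm:tensor}. Assume that it holds for $r$ and all $T$. We must prove the chain condition for $(\fd_r/\fd_{r+1}) \otimes T$. \\

\noindent \emph{Step 1: an auxiliary algebra.} Let $\Pi$ be the finitely generated algebra of symmetric elements in $\CO^{\otimes r}$. It is generated by the power sums $\pi_f = \sum_i f^{(i)}$, and it acts on $\Lambda_r$ by multiplying the factor $\CO^{\otimes r}$. Consider the $\fg$--equivariant pairing:
$$
(S \otimes \Pi) \otimes \Lambda_r \twoheadrightarrow \fd_r/\fd_{r+1}, \qquad (y \otimes \pi) \otimes \lambda \mapsto y \cdot \phi(\pi \lambda)
$$
Its left kernel is a $\fg$--invariant ideal of $S \otimes \Pi$, and we let $C$ be the quotient algebra. Then $\fd_r/\fd_{r+1}$ is a quotient of $C \otimes \Lambda_r$. Since $\Lambda_r$ is a tensor module, it suffices to prove the chain condition for stable $S$--submodules of $C \otimes T$, for all $T$. \\

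\noindent Let $\fa_0 \subset \Pi \otimes \CO$ be the ideal generated by the elements $\chi_c(x_c)$ for $1 \leq c \leq e$, where:
$$
\chi_c(t) = \prod_{i=1}^r \big( t - x_c^{(i)} \big) \in \Pi[t]
$$
By \eqref{eqn:minors} and \eqref{eqn:ch}, the multiplication map $\Pi \otimes G \rightarrow C$ kills $\fa_0 (\Pi \otimes G)$. Its image is thus a finite $\Pi$--module, and so $C$ is a finitely generated algebra. By \eqref{eqn:minors} and \eqref{eqn:swap}, we have $\pi \cdot \phi(\lambda) = \phi(\pi\lambda)$ in $C$. Therefore:
\begin{equation}
\label{eqn:conductor}
\text{the image } \fc \text{ of } \fd_r \text{ in } C \text{ is an ideal of } C
\end{equation}

\noindent \emph{Step 2: modules over $C$.} Let $C'$ be either $C$ or the Rees algebra $\bigoplus_{j \geq 0} \fc^j t^j \subset C[t]$. We claim that stable $C'$--submodules of $C' \otimes T$ satisfy the chain condition. \\

\noindent An element $\sum \pi_i \otimes v_i \in \Pi \otimes \fg$ acts on $C$ as the derivation $\sum \pi_i v_i$. For $q \gg 0$, the elements of $\alpha(\fa_0^q (\Pi \otimes L))$ act by zero. Indeed, by \eqref{eqn:continuity} they send $u \in G$ into $\fa_0(\Pi \otimes G)$, which vanishes in $C$. They also send $f \in \CO$ into $\fa_0$. Since $v(\pi_f) = \pi_{v(f)}$ and the map $\pi \otimes g \mapsto \pi \pi_g$ kills $\fa_0$, they kill $\pi_f$ as well. \\

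\noindent Let $\fa \subset C' \otimes \CO$ be the cofinite ideal generated by $\fa_0^q \fn$. A stable $C'$--submodule of $C' \otimes T$ is preserved by $C' \otimes \alpha(\fn L) \supset \fg(\fa)$. We have just seen that $\fg(\fa)$ kills $C'$, so it acts on $C' \otimes T$ by the $C'$--linear operators of Theorem \ref{thm:tensor}. That Theorem proves the claim. \\

\noindent \emph{Step 3: descent to $S$.} Let $N_1 \subset N_2 \subset ...$ be stable $S$--submodules of $C \otimes T$. By Step 2, we may assume that $CN_i = N'$ does not depend on $i$. Then \eqref{eqn:conductor} gives:
$$
N' \supset N_i \supset \fd_r N_i = \fc C N_i = \fc N'
$$
The module $\bigoplus_j \big( N' \cap (\fc^j \otimes T) \big) t^j$ over the Rees algebra is generated in bounded degree. This follows from Step 2, as the submodules generated in degrees $\leq j$ are stable. Hence for $j \gg 0$ we have:
$$
N' \cap (\fc^j \otimes T) \subset \fc N'
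$$
So the $N_i$ are determined by their images in $(C/\fc^j) \otimes T$. This module is filtered by the modules $(\fc^m/\fc^{m+1}) \otimes T$ for $m<j$, which are quotients of:
$$
(S/\fd_r) \otimes \Pi \otimes \Lambda_r^{\otimes m} \otimes T
$$
As $\Pi$ is a direct summand of the tensor module $\CO^{\otimes r}$, the induction hypothesis applies.
\end{proof}

\subsection{}
\label{sub:gr}

If a vector space has an exhaustive increasing filtration indexed by the non-negative integers, then $I \subsetneq I'$ implies $\gr I \subsetneq \gr I'$. Therefore, chain conditions may be checked after passing to the associated graded.

\begin{theorem}
\label{thm:sym}
Let $\fg$ be admissible. Let $M$ be a $\fg$--module with a finite filtration whose quotients are negligible, except for one which is a quotient of an elementary module $E$. Then the $\fg$--invariant ideals of $\Sym(M)$ satisfy the ascending chain condition.
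\end{theorem}

\begin{proof}
Refine the filtration and choose $\fn$ so that $\alpha(\fn L)$ kills the negligible quotients. The filtration induces one on $\Sym(M)$, whose associated graded is $\Sym(\gr M)$. This algebra is a quotient of $B \otimes \Sym(E)$, compatibly with $\alpha(\fn L)$, for a finitely generated algebra $B$ with trivial action. Using Subsection \ref{sub:gr} twice, it suffices to prove the chain condition for stable ideals of $B \otimes \Sym(E)$ which are graded by the degree in $E$. As in the proof of Theorem \ref{thm:tensor}, we may assume that this holds for all proper quotients of $B$, and that $B$ is a domain. \\

\noindent Let $I \neq 0$ be such an ideal, and let $\widetilde{I}$ be its preimage in $S = B \otimes \Sym(G)$ under \eqref{eqn:ev}. We claim that:
\begin{equation}
\label{eqn:contains}
\widetilde{I} \supset \beta \fd_r \qquad \text{for some } 0 \neq \beta \in B \text{ and } r \geq 1
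\end{equation}
Choose a non-zero graded component of $I$, of degree $n$. If $n=0$, the claim is clear. Otherwise, apply Proposition \ref{prop:density} to this component, with a constant word $w$, the symmetrizer $\e$, and $\fa = B \otimes \fn$. We obtain $\widetilde{I} \supset \beta \mu(J^p G^{\otimes n})$. Since $\widetilde{I}$ is an ideal, Claim \ref{claim:large} implies \eqref{eqn:contains}. \\

\noindent Thus $(B \otimes \Sym(E))/I$ has a submodule generated by $\beta$, which is a quotient of $S/\fd_r$. The quotient by this submodule is a quotient of $(B/\beta) \otimes \Sym(E)$. Both satisfy the chain condition, by Proposition \ref{prop:finite rank} and by our assumption, respectively. So every chain which starts with $I$ stabilizes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $Z$ be the given finite set, and let $\fg$ be the image of:
$$
\alpha : \CO \rightarrow \Theta, \qquad f \mapsto \{f,\cdot\}
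$$
Conditions (a) and (b) are clear. The linear parts of those elements of $\fg$ which vanish at $y \in X^\circ$ form $\mathfrak{sp}(T_yX)$. Hence $\fg$ spans the tangent space of $T^*X^\circ$ at every point off the zero section, which proves (c). \\

\noindent The object $\CO_D$ has rank $1$, and elementary objects have positive rank. So exactly one of them occurs in the filtration of Proposition \ref{prop:filtration}. Therefore, Theorem \ref{thm:sym} applies to $M = \fz \oplus \CO$, for any finite-dimensional trivial module $\fz$. \\

\noindent Now let $\fL$ be a central extension of $A$ by $\fz$, where $A$ is either $\CO$ or a quantization. We apply Subsection \ref{sub:gr} to two-sided ideals of $U(\fL)$, in three stages. First, the PBW filtration turns them into ideals of $\Sym(\fL)$ preserved by the adjoint action. Second, placing $\fz$ in degree $0$ and $\fL$ in degree $\leq 1$ turns these into ideals of $\Sym(\fz \oplus A)$ preserved by $A$. Third, if $A$ is a quantization, we filter by placing $A_i$ in degree $\leq i$. For $f \in A_i$, the derivation $[f,\cdot]$ raises the degree by at most $i - \kappa$, and induces the Hamiltonian vector field of the symbol of $f$. In all cases we arrive at $\fg$--invariant ideals of $\Sym(\fz \oplus \CO)$.
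\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cartan}]
Take $Z = \emptyset$. By the PBW theorem, it suffices to find an admissible $\fg \subset \fL$ such that Theorem \ref{thm:sym} applies to $M = \fL$. \\

\noindent For a contact distribution $\CH \subset \Theta$, take $\fg = \fL$. The projection $\fL \rightarrow \Theta/\CH$ is an isomorphism of $\fg$--modules, and its inverse is a differential operator. This gives (a). In formal Darboux coordinates, one sees that (b) holds. One also sees that the linear parts of the contact fields which vanish at $y$ include $\mathfrak{sp}(\CH_y)$, the grading operator, and $\text{Hom}(T_yX/\CH_y,\CH_y)$. Thus $\fg$ is infinitesimally transitive on each of three strata of $T^*X$: the zero section, the rest of $\CH^\perp$, and the complement of $\CH^\perp$. The second stratum is symplectic of dimension $d+1 < 2d$, so it is not coisotropic. This gives (c). Finally, $\Theta/\CH$ is a $\fg$--sheaf of rank $1$, so Proposition \ref{prop:filtration} provides the required filtration of $\fL$. \\

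\noindent For a volume form, identify $\Theta = \Omega^{d-1}$, so that $\fL$ consists of the closed forms. Let $\fg$ consist of the exact ones. Then $[\fL,\fL] \subset \fg$, and $\fL/\fg = H^{d-1}_{\text{dR}}(X)$ is negligible. Conditions (a) and (b) are clear, and (c) holds because the linear parts at $y$ form $\mathfrak{sl}(T_yX)$. The $\fg$--module $\fg$ is a quotient of $h(\CM)$, where $\CM \subset \Theta_D$ is the image of $(\Omega^{d-2})_D$ under the de Rham differential. Since $\CM$ is killed by the divergence $\Theta_D \rightarrow \CO_D$, it has rank $\leq d-1$. \\

\noindent It remains to show that any non-zero subobject $\CN \subset \Theta_D$ has rank $\geq d-1$, for then only one elementary object occurs in the filtration of $\CM$. The sheaf $\gr \CN^\circ$ is a non-zero $\fg$--invariant subsheaf of the pull-back of $TX$ to $T^*X$. Off the zero section, it is a subbundle by transitivity. Its fiber at a covector $\xi \neq 0$ is a non-zero subspace of $T_yX$, preserved by the stabilizer of $\xi$ in $\mathfrak{sl}(T_yX)$. Every such subspace contains $\ker \xi$.
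\end{proof}

\begin{remark}
In the proof of Theorem \ref{thm:sym}, the assumption $d \geq 2$ serves only to extend sheaves across $Z$ in Proposition \ref{prop:embed}. So the Theorem also holds for a smooth curve and $Z = \emptyset$. With $\fg = \Theta$, this covers the Witt and Virasoro algebras.
\end{remark}

\section{Appendix}

\begin{proof}[Proof of Proposition \ref{prop:embed}]
Let $\CE_0$ be a step of the good filtration of Subsection \ref{sub:category} which generates $\CE^\circ$. For $j \geq 0$, consider the sheaf on $X^\circ$:
$$
V = \Big\{ \psi \in \mathcal{H}om_{\CD}(\CE^\circ,\CD) \text{ such that } \psi(\CE_0) \subset \CD_{\leq j} \Big\}
$$
with functions acting by left multiplication on $\CD$. Evaluation at local generators of $\CE_0$ embeds $V$ into a finite sum of copies of $\CD_{\leq j}$, and $V$ is coherent. It is non-zero for $j \gg 0$. Indeed, since $\CE$ has positive rank, $\Gamma(X_f,\CE^\circ)$ is not a torsion module over the Ore domain $\CD(X_f)$. It thus maps non-trivially to the skew field of fractions, and we may clear denominators on the left. \\

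\noindent The Lie algebra $\fg$ acts on $V$, compatibly with the Leibniz rule, by:
\begin{equation}
\label{eqn:dual}
(v\psi)(P) = v \cdot \psi(P) - \psi(vP) = [v,\psi(P)] - \psi(\widetilde{v}(P))
\end{equation}
In particular, $V$ is locally free. For a local section $P$ of $\CE_0$, property \eqref{eqn:star} shows that $\ell \mapsto (\alpha(\ell)\psi)(P)$ is a differential operator into $\CD_{\leq j}$ with respect to right multiplication. It is then also one with respect to left multiplication, because commutators with $j+1$ functions kill $\CD_{\leq j}$. So $\ell \mapsto \alpha(\ell)\psi$ is a differential operator, and the same holds for sections of the dual bundle $V^\vee$. Since $Z$ has codimension $\geq 2$, the $\CO$--module:
$$
F = \Gamma(X^\circ,V^\vee)
$$
is finitely generated (it is a reflexive module over the normalization of $X$). So $F$ is a saturated $\fg$--sheaf. The evaluation map:
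$$
\CE^\circ \longrightarrow \mathcal{H}om_\CO(V,\CD) = V^\vee \otimes_\CO \CD = (F_D)^\circ
$$
is $\CD$--linear and non-zero, and it commutes with $\fg$ by \eqref{eqn:dual}. It is therefore injective. \\

\noindent By Kashiwara's equivalence, an embedding $\CE^\circ \subset (F_D)^\circ$ gives an embedding of $\CE$ into $F_D$ over $\BA^e \backslash Z$. The quotients of the order filtration on $F_D$ are finite direct sums of copies of $F$. If $F$ is saturated, it follows that $\Gamma(\BA^e \backslash Z, F_D) = F_D$. Taking sections yields a map $\CE \rightarrow F_D$ whose kernel is supported on $Z$, and is therefore zero.
\end{proof}

\begin{proof}[Proof of Claim \ref{claim:large}]
The alternating elements are spanned by $\Alt(m)$, where $m = m_1 \otimes ... \otimes m_r$ and the $m_i$ are monomials in $x_1,...,x_e$. Define the \textbf{weight} of $m$ as the sum of the squares of all its exponents. By induction on the weight, it suffices to express $\Alt(m)$ through terms of smaller weight, modulo the ideal in the Claim. We may assume that the $m_i$ are distinct, as otherwise $\Alt(m) = 0$. \\

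\noindent Choose a monic polynomial $\chi \in \BC[t]$ such that $\chi(x_c) \in \fn$ for all $c$, and put $k_0 = p \deg \chi$. If $r > (k_0 + n(p+1))^e$, then some variable $x = x_c$ appears in $m_1,...,m_r$ with more than $k_0 + n(p+1)$ different exponents. After permuting the factors, we may thus assume that its exponents $k_1,...,k_n$ in $m_1,...,m_n$ satisfy:
$$
k_1 \geq k_0, \qquad k_{i+1} - k_i > p
$$
Let $\rho = (0,1,...,n-1)$. The polynomial:
$$
\delta = \prod_{i=1}^n \chi \big( x^{(i)} \big)^p \prod_{1 \leq i < j \leq n} \big( x^{(j)} - x^{(i)} \big)^p \ \in \ J^p
$$
contains the monomial with exponents $(k_0,...,k_0) + p\rho$, with coefficient $1$. This monomial divides $m$, and we let $m'$ be the quotient. Then $\Alt(\delta m')$ lies in our ideal. \\

\noindent The vector $k' = (k_1,...,k_n) - p\rho$ is strictly increasing. In any monomial of $\delta m'$, the exponents of $x^{(1)},...,x^{(n)}$ are bounded componentwise by $k' + b$, where $b$ is an exponent of the second product in $\delta$. Such a vector $b$ lies in the convex hull of the permutations of $p\rho$. Hence $|b| \leq |p\rho|$, and $k' \cdot b < k' \cdot p\rho$ unless $b = p\rho$. It follows that every monomial of $\delta m'$ other than $m$ has smaller weight than $m$.
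\end{proof}

\begin{proof}[Proof of Claim \ref{claim:trace}]
For \eqref{eqn:ch}, we may assume that $a = \det(g_j(y_i))_{1 \leq i,j \leq r}$. Consider the square matrix whose rows, for $0 \leq i \leq r$, are:
$$
\Big( 1, \ (t - f(y_i))g_1(y_i), \ ..., \ (t - f(y_i))g_r(y_i) \Big)
$$
Its determinant is a polynomial in $t$, whose coefficients are alternating in $y_0,...,y_r$. Setting $t = f(y_0)$ turns the top row into $(1,0,...,0)$, and the determinant into \eqref{eqn:ch}. \\

\noindent Symmetric functions preserve alternating ones, so the set of those $\pi$ which satisfy \eqref{eqn:swap} for all $a,a'$ is a subalgebra. It thus suffices to take $\pi = \pi_f = \sum_i f^{(i)}$. For any $g \in \CO$ and any $l$, we have the following congruence modulo $\fA_{r+1}$:
\begin{equation}
\label{eqn:cramer}
a(y_1,...,y_r) g(z_l) \equiv \sum_{i=1}^r a(y_1,...,y_{i-1},z_l,y_{i+1},...,y_r) g(y_i)
\end{equation}
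because the difference of the two sides is alternating in $y_1,...,y_r,z_l$. By linearity, we may also let $g$ depend on the points $z_j$ with $j \neq l$. Write $c = a(y_1,...,y_r)a'(z_1,...,z_r)$, and let $c_{il}$ be the result of exchanging $y_i$ and $z_l$ in $c$. Taking $g(z_l) = f(z_l)a'(z_1,...,z_r)$ in \eqref{eqn:cramer} gives the first congruence below. The second one is obtained in the same way, with $f$ omitted and the roles of $y$ and $z$ reversed:
$$
f(z_l) c \equiv \sum_{i=1}^r f(y_i) c_{il}, \qquad c \equiv \sum_{l=1}^r c_{il}
$$
Therefore, $\pi_f(z) c \equiv \sum_{i,l} f(y_i) c_{il} \equiv \pi_f(y) c$, which is \eqref{eqn:swap}.
\end{proof}

\end{document}
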